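\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\bp}{\mathbf{p}}

\begin{document}

\title{Dimension-free estimates on the injective norm of random tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The injective norm of a tensor is at least the largest Euclidean norm of its fibres. We show that for every tensor $X$ of order $r$ with independent centred Gaussian entries, of arbitrary variances, this can be reversed on average:
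\[
\E\|X\|_{\inj}\le C\,r^{3/2}\;\E\max_{F\text{ fibre}}\|X_F\|_2 ,
\]
where $C$ is an absolute constant. This settles the tensor version of Lata{\l}a's conjecture, whose matrix case is a theorem of Lata{\l}a, van Handel and Youssef. We deduce Seginer's theorem for tensors with independent identically distributed centred entries, with no further assumption on their law. For Gaussian tensors we also give two-sided estimates on arbitrary products of $\ell_p$-balls, with constants independent of the exponents. The proof starts from a bound of Galicer, Muro and Sevilla-Peris for the increments of random Steiner polynomials, which we refine and combine with a Gaussian comparison.
\end{abstract}
\maketitle

\section{Introduction}

A central result on nonhomogeneous random matrices, conjectured by Lata{\l}a and proved by Lata{\l}a, van Handel and Youssef \cite{LHY}, states that every matrix $X=(X_{ij})$ with independent centred Gaussian entries satisfies
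\begin{equation}\label{matrix}
\E\|X\|\le C\Big(\E\max_i\big(\textstyle\sum_j X_{ij}^2\big)^{1/2}+\displaystyle\E\max_j\big(\textstyle\sum_i X_{ij}^2\big)^{1/2}\Big),
\end{equation}
where $C$ depends neither on the size of the matrix nor on the variances. Since the operator norm dominates the norm of each row and each column, this determines the order of $\E\|X\|$. Seginer \cite{Seg} had earlier proved \eqref{matrix} for independent identically distributed centred entries with an arbitrary law. Both proofs count closed walks in traces of powers of the matrix.

Both statements make sense for tensors. Write $[n]=\{1,\dots,n\}$, let $r\ge2$ and let $I=[n_1]\times\dots\times[n_r]$. The \emph{injective norm} of a real tensor $A=(A_t)_{t\in I}$ is
\[
\|A\|_{\inj}=\sup\Big\{\sum_{t\in I}A_t\,x^1_{t_1}\cdots x^r_{t_r}\ :\ \|x^1\|_2\le 1,\dots,\|x^r\|_2\le1\Big\}.
\]
Applied to the centred adjacency tensor of a hypergraph, it gives the second eigenvalue of Friedman and Wigderson \cite{FW}. The role of rows and columns is played by the \emph{fibres}, the subsets $F$ of $I$ obtained by fixing all the coordinates but one. We put $A_F=(A_t)_{t\in F}$ and $\|A\|_{\fib}=\max_F\|A_F\|_2$, so that
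\begin{equation}\label{trivial}
\max_{t}|A_t|\le\|A\|_{\fib}\le\|A\|_{\inj}.
\end{equation}
Let $X=(b_tg_t)_{t\in I}$, where the $b_t$ are real numbers and the $g_t$ are independent standard Gaussian variables. The tensor version of Lata{\l}a's conjecture asks whether
\begin{equation}\label{problem}
\E\|X\|_{\inj}\le C_r\,\E\|X\|_{\fib}
\end{equation}
with a constant depending only on $r$. To our knowledge this has remained open for every $r\ge3$. So has its weaker consequence
\begin{equation}\label{BvH}
\E\|X\|_{\inj}\le C_r\Big(\|b\|_{\fib}+\max_t|b_t|\,\sqrt{\log (2|I|)}\Big),
\end{equation}
which for matrices is due to Bandeira and van Handel \cite{BvH}. One obstacle is that the injective norm is no longer an eigenvalue of a matrix, so the trace method does not apply.

Galicer, Muro and Sevilla-Peris \cite{GMS}, in their work on von Neumann's inequality, considered random signs on a partial Steiner system on $n$ points. This is a case in which each fibre carries at most one nonzero coefficient, and they obtained a bound of order $\log^{3/2}n$. For general variances, estimates that are sharp up to logarithmic factors were given by Bandeira, Gopi, Jiang, Lucca and Rothvoss \cite{BGJLR}. Boedihardjo \cite{Boe} then proved, for $I=[n]^r$, that
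\begin{equation}\label{Boe}
\E\|X\|_{\inj}\le C_r\Big(\|b\|_{\fib}+\max_t|b_t|\,\log^2n\Big).
\end{equation}
If $b$ takes the values $0$ and $1$ and has $d$ ones in each fibre, \eqref{Boe} gives the right order only for $d$ at least of order $\log^4n$. Recently, logarithmic losses were removed for sparse random tensors and hypergraphs by Lucca and Pesenti \cite{LP} and by Zhou and Zhu \cite{ZZ}. The former also extend Seginer's theorem to tensors under a moment equivalence assumption on the entries.

Our starting point is the argument of \cite[Lemma 2.3]{GMS}. There the variables are changed one at a time and the remaining ones are summed out. This controls the increments of a process with many random coefficients by a distance between vectors in only $n$ coordinates. We carry out this step with relative increments, and we keep the weight that each coordinate receives. Instead of estimating an entropy integral, we then dominate the resulting distance by that of an explicit Gaussian process whose supremum is easy to bound. This gives our main result.

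\begin{theorem}\label{main}
Let $r\ge2$.
\begin{enumerate}
\item\label{gauss} There is an absolute constant $C$ such that, for all $n_1,\dots,n_r$ and all real $(b_t)_{t\in I}$, the Gaussian tensor $X=(b_tg_t)_{t\in I}$ satisfies
\[
\tfrac13\,\Lambda\le\E\|X\|_{\fib}\le\E\|X\|_{\inj}\le C\,r^{3/2}\Lambda,
\qquad\text{where }\Lambda=\|b\|_{\fib}+\E\max_t|b_tg_t| .
\]
In particular, \eqref{problem} and \eqref{BvH} hold.
\item\label{iid} There is a constant $C_r$ such that, for every $n$ and every tensor $X=(X_t)_{t\in[n]^r}$ with independent identically distributed entries of mean zero,
\[
\E\|X\|_{\fib}\le\E\|X\|_{\inj}\le C_r\,\E\|X\|_{\fib}.
\]
\end{enumerate}
\end{theorem}

\noindent We prove this in Section~\ref{proofs}, after establishing in Section~\ref{forms} an estimate valid on all products of $\ell_p$-balls. The argument does not use the matrix case, so it also gives a short proof of \eqref{matrix}.

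\section{Weighted Gaussian multilinear forms}\label{forms}

When all the variances are equal, Chevet's inequality \cite{Che} bounds a Gaussian bilinear form by two Gaussian linear forms, one for each variable. Van Handel \cite{vH} used a weighted version of this comparison to study \eqref{matrix}. It gives the conjectured bound for symmetric matrices whose matrix of variances is positive semidefinite, and leaves an error term in general. Gaussian comparison is also behind \eqref{Boe}. In this section we modify the comparison process so that no error term appears.

We begin by fixing notation. We write $a\ll_r a'$ if $a\le C_ra'$ with $C_r$ depending only on $r$, and $a\sim_r a'$ if also $a'\ll_r a$. The conjugate of $p\in[1,\infty]$ is $p'$. The letter $\gamma$ stands for a standard Gaussian variable or vector. We denote by $\F_k$ the family of fibres in which the $k$-th coordinate is free. These fibres form a partition of $I$.

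Fix $\bp=(p_1,\dots,p_r)\in[1,\infty]^r$ and let $B$ be the set of all $x=(x^1,\dots,x^r)$ with $x^k\in\R^{n_k}$ and $\|x^k\|_{p_k}\le1$. For $x\in B$ and $t\in I$ write $x_t=x^1_{t_1}\cdots x^r_{t_r}$, and let
\[
\|A\|_{\bp}=\sup_{x\in B}\sum_{t\in I}A_tx_t .
\]
Thus $\|A\|_{\inj}=\|A\|_{(2,\dots,2)}$. Given the coefficients $b$, define for $k\in[r]$ and $i\in[n_k]$
\[
s_{k,i}(x)=\Big(\sum_{t:\,t_k=i}b_t^2\prod_{l\ne k}(x^l_{t_l})^2\Big)^{1/2},
\qquad P_{k,i}(x)=x^k_i\,s_{k,i}(x).
\]
Note that $s_{k,i}(x)$ does not depend on $x^k$, and that
\begin{equation}\label{slice}
P_{k,i}(x)^2=\sum_{t:\,t_k=i}b_t^2x_t^2 .
\end{equation}
For $a\in\R^{n_k}$ put
\[
M_k(a)=\sup_{x\in B}\sum_i a_iP_{k,i}(x)=\sup_{x\in B}\big\|(a_is_{k,i}(x))_i\big\|_{p_k'},
\qquad \sigma_k=M_k(1,\dots,1).
\]
The function $M_k$ is a seminorm. It depends only on the moduli $|a_i|$ and is nondecreasing in each of them. Hence Jensen's inequality gives
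\begin{equation}\label{jensen}
\sigma_k\le\sqrt{\pi/2}\;\E M_k(\gamma).
\end{equation}

We will use the Sudakov--Fernique inequality, see e.g.\ \cite[Theorem 7.2.11]{Ver}.

\begin{theorem}\label{SF}
Let $(Z_x)_{x\in T}$ and $(Y_x)_{x\in T}$ be centred Gaussian processes on a finite set $T$. If $\E(Z_x-Z_y)^2\le\E(Y_x-Y_y)^2$ for all $x,y\in T$, then $\E\max_xZ_x\le\E\max_xY_x$.
\end{theorem}

The process we want to estimate is
\[
Z_x=\sum_{t\in I}b_tg_tx_t,\qquad x\in B .
\]
We measure the change of a coordinate by the relative distance
\[
\rho(u,v)=\frac{|u-v|}{|u|+|v|}\in[0,1],\qquad \rho(0,0)=0 .
\]
If $uv>0$, then
\begin{equation}\label{tanh}
\rho(u,v)=\tanh\big(\tfrac12|\log(u/v)|\big),
\end{equation}
and we recall that $\tanh$ is increasing and subadditive on $[0,\infty)$. The next lemma is our version of \cite[Lemma 2.3]{GMS}.

\begin{lemma}\label{increments}
For all $x,y\in B$,
\[
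\E(Z_x-Z_y)^2\le 2r\sum_{k=1}^r\sum_{i=1}^{n_k}\rho(x^k_i,y^k_i)^2\,\big(P_{k,i}(x)^2+P_{k,i}(y)^2\big).
\]
\end{lemma}

\begin{proof}
We first check that $\rho(u\tilde u,v\tilde v)\le\rho(u,v)+\rho(\tilde u,\tilde v)$ for all real numbers. This is clear if one of the terms on the right equals $1$, or if one of the pairs $(u,v)$, $(\tilde u,\tilde v)$ is $(0,0)$. In the remaining case $uv>0$ and $\tilde u\tilde v>0$, and the inequality follows from \eqref{tanh}.

By induction, $\rho(x_t,y_t)\le\sum_k\rho(x^k_{t_k},y^k_{t_k})$. The Cauchy--Schwarz inequality now yields
\[
(x_t-y_t)^2=\rho(x_t,y_t)^2(|x_t|+|y_t|)^2\le 2r\,(x_t^2+y_t^2)\sum_{k=1}^r\rho(x^k_{t_k},y^k_{t_k})^2 .
\]
Multiply by $b_t^2$ and sum over $t$. In the $k$-th term, group the indices according to the value of $t_k$ and apply \eqref{slice}.
\end{proof}

The obvious candidate for a comparison is $\sum_{k,i}\gamma_{k,i}P_{k,i}(x)$, with independent Gaussian coefficients. Its increments may be too small, because $x^k_i$ can grow while $s_{k,i}(x)$ decreases and their product stays the same. To detect such a change we let the direction of the Gaussian coefficient depend on the relative size of the two factors. The directions are taken from the following curve, which is a standard way of placing the truncated metric of the line in a Hilbert space.

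Let $(e_m)_{m\in\Z}$ be the canonical basis of $\ell_2(\Z)$ and define
\[
h(m+\alpha)=\cos\big(\tfrac{\pi\alpha}{2}\big)e_m+\sin\big(\tfrac{\pi\alpha}{2}\big)e_{m+1},
\qquad m\in\Z,\ 0\le\alpha\le1 .
\]
Each $h(\tau)$ is a unit vector, and
\begin{equation}\label{curve}
0\le\langle h(\tau),h(\tau')\rangle\le1-\tfrac14\min\{1,|\tau-\tau'|^2\}.
\end{equation}
To see this, note that $\cos(\pi\alpha/2)=1-2\sin^2(\pi\alpha/4)\le1-\alpha^2$ for $\alpha\in[0,1]$. If $\tau$ and $\tau'$ lie in the same interval $[m,m+1]$, the inner product is $\cos(\pi|\tau-\tau'|/2)$. If $\tau=m-\alpha$ and $\tau'=m+\beta$ with $\alpha,\beta\in[0,1]$, it is
\[
\cos(\pi\alpha/2)\cos(\pi\beta/2)\le1-\max\{\alpha,\beta\}^2\le1-(\alpha+\beta)^2/4 .
\]
In all other cases, up to exchanging $\tau$ and $\tau'$, it is zero.

Given $1<p<\infty$, $u\in\R$ and $s\ge0$ with $us\neq0$, we set
\[
\tau_p(u,s)=\log|u|-\frac1p\log|us|,\qquad \Phi_p(u,s)=us\;h\big(\tau_p(u,s)\big).
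\]
If $us=0$ we set $\tau_p(u,s)=0$ and $\Phi_p(u,s)=0$. The first part of the next lemma says that $\Phi_p$ detects the increments in Lemma~\ref{increments}. The second says that $\tau_p$ can be large only when Young's inequality for $|u|s$ is far from being an equality.

\begin{lemma}\label{embedding}
Let $1<p<\infty$, $u,v\in\R$ and $s,w\ge0$. Then
\begin{align}
\rho(u,v)^2\,(u^2s^2+v^2w^2)&\le 8\,\|\Phi_p(u,s)-\Phi_p(v,w)\|_2^2,\label{separate}\\
|us|\,|\tau_p(u,s)|&\le\frac{|u|^p}{p}+\frac{s^{p'}}{p'} .\label{young}
\end{align}
\end{lemma}

\begin{proof}
Write $P=us$, $Q=vw$ and $D=\|\Phi_p(u,s)-\Phi_p(v,w)\|_2^2$. If $PQ\le0$, the first inequality in \eqref{curve} gives $D\ge P^2+Q^2$, and \eqref{separate} follows.

Assume that $PQ>0$, so that $uv>0$. Put $\delta=|\tau_p(u,s)-\tau_p(v,w)|$ and $\eta=\min\{1,\delta\}$. By \eqref{curve},
\[
D\ge(P-Q)^2+\tfrac12\,\eta^2PQ .
\]
The definition of $\tau_p$ gives $|\log(u/v)|\le\delta+|\log(P/Q)|$. Therefore $\rho(u,v)\le\eta+\rho(P,Q)$, by \eqref{tanh}. We also have $P^2+Q^2=(P-Q)^2+2PQ$ and $\rho(P,Q)^2(P^2+Q^2)\le(P-Q)^2$. Hence
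\begin{align*}
\rho(u,v)^2(P^2+Q^2)&\le2\eta^2\big((P-Q)^2+2PQ\big)+2(P-Q)^2\\
&\le4(P-Q)^2+4\eta^2PQ\le8D .
\end{align*}

For \eqref{young} we may suppose that $P\ne0$. With $\tau=\tau_p(u,s)$ we have $|u|^p=|P|e^{p\tau}$ and $s^{p'}=|P|e^{-p'\tau}$. The right-hand side of \eqref{young} is thus $|P|\,(e^{p\tau}/p+e^{-p'\tau}/p')$. The first summand in the bracket exceeds $\tau$ and the second exceeds $-\tau$. Both are positive, so their sum exceeds $|\tau|$.
\end{proof}

We also need to know how fast a Gaussian process grows along the curve $h$.

\begin{lemma}\label{growth}
Let $\Gamma=(\gamma_m)_{m\in\Z}$ be independent standard Gaussian variables and let $G=\sup_{m}(|\gamma_m|-|m|)\ge0$. Then
\[
|\langle\Gamma,h(\tau)\rangle|\le\sqrt2\,(G+1+|\tau|)\qquad\text{for every }\tau\in\R,
\]
and $G$ is stochastically dominated by $2+|\gamma|$.
\end{lemma}

\begin{proof}
If $m\le\tau\le m+1$, then $|\langle\Gamma,h(\tau)\rangle|\le\sqrt2\max\{|\gamma_m|,|\gamma_{m+1}|\}$, and both $|m|$ and $|m+1|$ are at most $1+|\tau|$. This proves the first claim.

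Shifting the Gaussian density shows that $\PP(|\gamma|>u+v)\le e^{-v^2/2}\,\PP(|\gamma|>u)$ for $u,v\ge0$. Since $\sum_{m\in\Z}e^{-m^2/2}<3$, for $u\ge0$ we get
\[
\PP(G>u+2)\le\sum_{m\in\Z}\PP(|\gamma|>u+2+|m|)\le3e^{-2}\,\PP(|\gamma|>u)\le\PP(|\gamma|>u).\qedhere
\]
\end{proof}

With these tools we obtain a Chevet-type theorem for arbitrary variances, orders and exponents.

\begin{theorem}\label{chevet}
For every $\bp\in[1,\infty]^r$ and all real $(b_t)_{t\in I}$, the tensor $X=(b_tg_t)_{t\in I}$ satisfies
\[
\frac1{\sqrt2}\max_{1\le k\le r}\E M_k(\gamma)\le\E\|X\|_{\bp}\le35\sqrt r\,\sum_{k=1}^r\E M_k(\gamma).
\]
\end{theorem}

\begin{proof}
For fixed dimensions, all the terms are continuous functions of $(1/p_1,\dots,1/p_r)$. We may therefore assume that $1<p_k<\infty$ for every $k$. We may also assume that $b\ne0$, so that each $\sigma_k$ is positive.

We start with the upper bound. Take independent copies $\Gamma_{k,i}$ of the sequence $\Gamma$ of Lemma~\ref{growth}, let $G_{k,i}$ be the corresponding copies of $G$, and define
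\[
Y_x=\sum_{k=1}^r\sigma_k\sum_{i=1}^{n_k}\Big\langle\Gamma_{k,i},\,\Phi_{p_k}\Big(x^k_i,\frac{s_{k,i}(x)}{\sigma_k}\Big)\Big\rangle,\qquad x\in B .
\]
Each $Y_x$ is a finite linear combination of independent Gaussian variables. By independence and \eqref{separate},
\[
\E(Y_x-Y_y)^2\ge\frac18\sum_{k,i}\rho(x^k_i,y^k_i)^2\big(P_{k,i}(x)^2+P_{k,i}(y)^2\big).
\]
Lemma~\ref{increments} then gives
\begin{equation}\label{compare}
\E(Z_x-Z_y)^2\le16r\,\E(Y_x-Y_y)^2 .
\end{equation}

Fix $x\in B$ and $k\in[r]$. Write $u_i=x^k_i$, $s_i=s_{k,i}(x)/\sigma_k$ and $\tau_i=\tau_{p_k}(u_i,s_i)$. We have $\|u\|_{p_k}\le1$ and, by the definition of $\sigma_k$, $\|s\|_{p_k'}\le1$. H\"older's inequality and \eqref{young} show that
\[
\sum_i|u_is_i|\le1,\qquad\sum_i|u_is_i|\,|\tau_i|\le1 .
\]
By Lemma~\ref{growth}, the $k$-th summand of $Y_x$ is at most
\[
\sqrt2\,\sigma_k\sum_i|u_is_i|\,(G_{k,i}+1+|\tau_i|)\le\sqrt2\,\Big(M_k\big((G_{k,i})_i\big)+2\sigma_k\Big),
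\]
and this bound does not depend on $x$. The variables $G_{k,i}$ are independent and each is stochastically dominated by $2+|\gamma|$. As $M_k$ is a monotone seminorm,
\[
\E M_k\big((G_{k,i})_i\big)\le2\sigma_k+\E M_k(\gamma).
\]
Combining this with \eqref{compare}, Theorem~\ref{SF} and \eqref{jensen}, we obtain for every finite $T\subset B$
\begin{align*}
\E\max_{x\in T}Z_x&\le4\sqrt{2r}\sum_{k=1}^r\big(\E M_k(\gamma)+4\sigma_k\big)\\
&\le4\sqrt2\,\big(1+4\sqrt{\pi/2}\,\big)\sqrt r\,\sum_{k=1}^r\E M_k(\gamma).
\end{align*}
The numerical factor is smaller than $35$. Since $x\mapsto Z_x$ is continuous, the upper bound follows by letting $T$ increase to a dense subset of $B$.

For the lower bound fix $k$, and let $B_+$ be the set of those $x\in B$ for which $x^l$ has nonnegative coordinates for every $l\ne k$. Put $W_x=\sum_i\gamma_iP_{k,i}(x)$, so that $M_k(\gamma)=\sup_{x\in B_+}W_x$. By \eqref{slice}, the vector $v_i(x)=(b_tx_t)_{t:\,t_k=i}$ has Euclidean norm $|P_{k,i}(x)|$.

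Let $x,y\in B_+$. If $x^k_iy^k_i\ge0$, then $|P_{k,i}(x)-P_{k,i}(y)|\le\|v_i(x)-v_i(y)\|_2$ by the triangle inequality. If $x^k_iy^k_i<0$, then $\langle v_i(x),v_i(y)\rangle\le0$, and so
\[
|P_{k,i}(x)-P_{k,i}(y)|^2\le2\|v_i(x)\|_2^2+2\|v_i(y)\|_2^2\le2\|v_i(x)-v_i(y)\|_2^2 .
\]
Summing over $i$ gives $\E(W_x-W_y)^2\le2\,\E(Z_x-Z_y)^2$. Theorem~\ref{SF}, applied to finite subsets of $B_+$, finishes the proof.
\end{proof}

When all the exponents are at most $2$, the quantities $M_k$ can be computed. To compare them with the fibres of $X$ we use the following well-known fact. Let $(U_j)$ and $(V_j)$ be finite families of nonnegative random variables, the $V_j$ being independent. If $K\ge1$ and $\PP(U_j>u)\le K\,\PP(V_j>u)$ for all $j$ and all $u>0$, then
\begin{equation}\label{maxima}
\E\max_jU_j\le2K\,\E\max_jV_j .
\end{equation}
Indeed, with $S=\sum_j\PP(V_j>u)$ we have
\[
\PP(\max_jU_j>u)\le K\min\{1,S\}\le2K(1-e^{-S})\le2K\,\PP(\max_jV_j>u),
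\]
and it remains to integrate in $u$.

\begin{corollary}\label{fibres}
If $1\le p_k\le2$ for every $k$, then
\[
\max_{1\le k\le r}\E\max_{F\in\F_k}\|X_F\|_{p_k'}\le\E\|X\|_{\bp}\le70\sqrt r\,\sum_{k=1}^r\E\max_{F\in\F_k}\|X_F\|_{p_k'} .
\]
\end{corollary}

\begin{proof}
The lower bound follows by taking canonical basis vectors in all the variables but one.

For the upper bound fix $k$ and $x\in B$. For $F\in\F_k$ let $\omega_F=\prod_{l\ne k}(x^l_{t_l})^2$, which is the same for all $t\in F$. Since $\|x^l\|_2\le1$, we have $\sum_F\omega_F\le1$. Denote by $b_{F,i}$ the coefficient $b_t$ with $t\in F$ and $t_k=i$. Then
\[
a_i^2s_{k,i}(x)^2=\sum_{F\in\F_k}\omega_F\,a_i^2b_{F,i}^2 .
\]
As $p_k'/2\ge1$, the triangle inequality in $\ell_{p_k'/2}$ gives
\[
M_k(\gamma)\le\max_{F\in\F_k}U_F,\qquad\text{where } U_F=\|(b_{F,i}\gamma_i)_i\|_{p_k'} .
\]
Each $U_F$ has the same law as $\|X_F\|_{p_k'}$. The latter variables are independent, because the fibres in $\F_k$ are disjoint. Apply \eqref{maxima} with $K=1$ and then Theorem~\ref{chevet}.
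\end{proof}

\begin{remark}\rm
For $r=2$, the order of $\E\|X\|_{\bp}$ in the range of Corollary~\ref{fibres} was conjectured by Gu\'edon, Hinrichs, Litvak and Prochno \cite{GHLP}. It was established by Lata{\l}a and Strzelecka \cite{LS} by a different method, with constants depending on the exponents. We claim no novelty for that case beyond the proof and the uniform constant.
\end{remark}

\section{Estimates on the injective norm of random tensors}\label{proofs}

We now return to the Euclidean case. Both parts of Theorem~\ref{main} use the elementary bound
\begin{equation}\label{tail}
e^{-v^2/2}\le4\,\PP(2|\gamma|>v),\qquad v\ge0 .
\end{equation}
It holds because $\PP(|\gamma|>v/2)\ge\sqrt{2/\pi}\,e^{-(v/2+1)^2/2}\ge\sqrt{2/\pi}\,e^{-1-v^2/4}$.

\begin{proof}[Proof of Theorem~\ref{main}--\eqref{gauss}]
By Jensen's inequality, $\|b_F\|_2\le\sqrt{\pi/2}\,\E\|X_F\|_2$ for every fibre $F$. Together with \eqref{trivial}, this gives the first two inequalities.

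For the last one fix $k$. In each fibre $F\in\F_k$ choose an index $t_F$ at which $|b_t|$ is largest. We may discard the fibres on which $b$ vanishes. The norm $\|X_F\|_2$ is a Lipschitz function of $(g_t)_{t\in F}$ with constant $|b_{t_F}|$, and its mean is at most $\|b\|_{\fib}$. The Gaussian concentration inequality and \eqref{tail} give, for $u>0$,
\[
\PP\big(\|X_F\|_2-\|b\|_{\fib}>u\big)\le\exp\Big(-\frac{u^2}{2b_{t_F}^2}\Big)\le4\,\PP\big(2|X_{t_F}|>u\big).
\]
The variables $X_{t_F}$ are independent, so \eqref{maxima} yields
\[
\E\max_{F\in\F_k}\|X_F\|_2\le\|b\|_{\fib}+16\,\E\max_t|X_t|\le16\Lambda .
\]
Corollary~\ref{fibres} now shows that $\E\|X\|_{\inj}\le1120\,r^{3/2}\Lambda$. Finally, \eqref{BvH} follows from $\E\max_t|g_t|\le\sqrt{2\log(2|I|)}$.
\end{proof}

For the second part we recall three standard facts, valid for any norm \cite[Chapters 4 and 6]{LT}. Let $(\varepsilon_t)$ be independent random signs, independent of everything else.
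\begin{itemize}
\item If the $X_t$ are independent and centred, then $\E\|(X_t)\|\le2\,\E\|(\varepsilon_t|X_t|)\|$.
\item If $|a_t|\le|b_t|$ for all $t$, then $\E\|(\varepsilon_ta_t)\|\le\E\|(\varepsilon_tb_t)\|$ (the contraction principle).
\item For all real $b_t$ we have $\E\|(\varepsilon_tb_t)\|\le\sqrt{\pi/2}\,\E\|(g_tb_t)\|$.
\end{itemize}
The last fact and \eqref{BvH} give
\begin{equation}\label{signs}
\E\|(\varepsilon_tb_t)\|_{\inj}\ll_r\|b\|_{\fib}+\max_t|b_t|\,\sqrt{\log(2|I|)} .
\end{equation}
This is enough for the small entries of $X$. For those of intermediate size, the idea is that they are dominated by the entries of a sparse Gaussian tensor.

\begin{proof}[Proof of Theorem~\ref{main}--\eqref{iid}]
Only the upper bound needs a proof. Since $\|X\|_{\inj}\le n^{r-1}\|X\|_{\fib}$, we may assume that $n\ge100$. Let $M=\E\|X\|_{\fib}$, which we may suppose positive, and put
\[
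L=\lfloor\log n\rfloor,\qquad\theta=4M/\sqrt L .
\]
By Markov's inequality,
\begin{equation}\label{markov}
\PP(\|X\|_{\fib}>4M)\le1/4 .
\end{equation}
Write $|X_t|=S_t+W_t+R_t$, where $S_t$, $W_t$ and $R_t$ are the restrictions of $|X_t|$ to the events $\{|X_t|\le\theta\}$, $\{\theta<|X_t|\le4M\}$ and $\{|X_t|>4M\}$. By symmetrization, it suffices to show that each of the tensors $(\varepsilon_tS_t)$, $(\varepsilon_tW_t)$ and $(\varepsilon_tR_t)$ has expected injective norm $\ll_rM$.

For the first one, we apply \eqref{signs} conditionally on $X$ and get
\[
\E\|(\varepsilon_tS_t)\|_{\inj}\ll_rM+\theta\sqrt{\log n}\ll_rM .
\]

For the third one, let $E_t$ be the event that $|X_{t'}|\le4M$ for all $t'\ne t$. It is independent of $X_t$, and $\PP(E_t)\ge3/4$ by \eqref{markov}. At most one of the variables $R_t\mathbf 1_{E_t}$ is nonzero, so their sum is at most $\max_t|X_t|$. Hence
\[
\E\|(\varepsilon_tR_t)\|_{\inj}\le\sum_t\E R_t\le\frac43\,\E\sum_tR_t\mathbf 1_{E_t}\le\frac43\,M .
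\]

It remains to treat $(\varepsilon_tW_t)$. For an integer $1\le m\le L$ let $q_m=\PP(|X_t|>4M/\sqrt m)$. Let $\pi_m$ be the probability that a given fibre contains at least $m$ entries of modulus larger than $4M/\sqrt m$. Such a fibre has norm larger than $4M$. There are at least $n$ disjoint fibres, so \eqref{markov} gives $(1-\pi_m)^n\ge3/4$, and therefore $\pi_m\le1/n$.

On the other hand, a fibre contains $m$ disjoint blocks of size $\lfloor n/m\rfloor\ge n/(2m)$. Asking for one such entry in each block, we find that $\pi_m\ge(1-e^{-nq_m/(2m)})^m$. Thus
\[
1-e^{-nq_m/(2m)}\le n^{-1/m}\le e^{-L/m}\le e^{-1}.
\]
Since $-\log(1-y)\le2y$ for $0\le y\le1/2$, we obtain
\[
q_m\le\frac{4m}{n}\,e^{-L/m}\le\frac{4L}{n}\,e^{-L/m}.
\]
Given $\theta\le u\le4M$, take $m=\lceil16M^2/u^2\rceil$. Then $1\le m\le L$, $4M/\sqrt m\le u$ and $m\le32M^2/u^2$. It follows that
\begin{equation}\label{middle}
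\PP(W_t>u)\le q_m\le\frac{4L}{n}\exp\Big(-\frac{u^2}{2\theta^2}\Big).
\end{equation}
The resulting bound on $\PP(W_t>u)$ also holds for $0\le u<\theta$, where the probability equals $\PP(W_t>\theta)$, and for $u>4M$, where it is zero.

As $n\ge100$, we have $16L/n\le1$. Let $(\delta_t)$ be independent $\{0,1\}$-valued variables with mean $16L/n$, independent of $(g_t)$. By \eqref{middle} and \eqref{tail}, $W_t$ is stochastically dominated by $2\theta\,\delta_t|g_t|$. We couple these variables independently for each $t$. The contraction principle, followed by \eqref{BvH} conditionally on $\delta$, gives
\[
\E\|(\varepsilon_tW_t)\|_{\inj}\le2\theta\,\E\|(\delta_tg_t)\|_{\inj}\ll_r\theta\,\big(\E\|\delta\|_{\fib}+\sqrt{\log n}\big).
\]
Each of the $rn^{r-1}$ fibres satisfies $\E\exp(\|\delta_F\|_2^2)\le\exp(16(e-1)L)$. By Jensen's inequality,
\[
\E\|\delta\|_{\fib}^2\le\log\sum_F\E\exp(\|\delta_F\|_2^2)\le\log(rn^{r-1})+16(e-1)L\ll_rL .
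\]
Consequently $\E\|(\varepsilon_tW_t)\|_{\inj}\ll_r\theta\sqrt L=4M$, as required.
\end{proof}

\subsection{Further consequences: bounded entries and homogeneous polynomials}

Inequality \eqref{BvH} passes to bounded entries that need not have the same law.

\begin{proposition}\label{bounded}
Let $(X_t)_{t\in I}$ be independent and centred, with $|X_t|\le K$ and $\E X_t^2=b_t^2$. Then
\[
\E\|X\|_{\inj}\ll_r\|b\|_{\fib}+K\sqrt{\log(2|I|)} .
\]
\end{proposition}

\begin{proof}
We may take $K=1$. Symmetrization and \eqref{signs} give
\[
\E\|X\|_{\inj}\ll_r\E\|X\|_{\fib}+\sqrt{\log(2|I|)} .
\]
Since $e^y\le1+(e-1)y$ on $[0,1]$, every fibre satisfies $\E\exp(\|X_F\|_2^2)\le\exp((e-1)\|b\|_{\fib}^2)$. There are at most $r|I|$ fibres, so Jensen's inequality gives $\E\|X\|_{\fib}^2\le\log(r|I|)+(e-1)\|b\|_{\fib}^2$.
\end{proof}

\begin{remark}\rm
Let $A$ be the adjacency tensor of an $r$-partite random hypergraph with independent edges of arbitrary probabilities. If each fibre contains at most $d$ edges on average, Proposition~\ref{bounded} gives $\E\|A-\E A\|_{\inj}\ll_r\sqrt d+\sqrt{\log(2|I|)}$.
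\end{remark}

We end with a two-sided inequality of Kahane--Salem--Zygmund type on the Euclidean ball, for arbitrary coefficients. For a polynomial $f$ on $\mathbb C^n$ write $\|f\|=\sup\{|f(z)|:\|z\|_2\le1\}$, and let $e_1,\dots,e_n$ now denote the unit multi-indices.

\begin{proposition}\label{polynomials}
Let $f(z)=\sum_{|\alpha|=r}c_\alpha g_\alpha z^\alpha$, where the $c_\alpha$ are real numbers and the $g_\alpha$ are independent standard Gaussian variables. Then
\[
\E\|f\|\sim_r\max_{|\beta|=r-1}\Big(\sum_{i=1}^nc_{\beta+e_i}^2\Big)^{1/2}+\E\max_{|\alpha|=r}|c_\alpha g_\alpha| .
\]
\end{proposition}

\begin{proof}
For $t\in[n]^r$ let $\alpha(t)=e_{t_1}+\dots+e_{t_r}$. Put $b_t=c_{\alpha(t)}$ and $X_t=c_{\alpha(t)}g_{\alpha(t)}$ if $t_1\le\dots\le t_r$, and $b_t=X_t=0$ otherwise. The entries of $X$ are independent, and $f(z)=\sum_tX_tz_{t_1}\cdots z_{t_r}$. Separating real and imaginary parts gives $\|f\|\le2^r\|X\|_{\inj}$. Along any fibre, $\alpha(t)$ runs through $\beta+e_1,\dots,\beta+e_n$ for some $\beta$. So $\|b\|_{\fib}$ is at most the first term on the right, and the upper bound follows from Theorem~\ref{main}--\eqref{gauss}.

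Conversely, the symmetric tensor $A$ associated with $f$ has entries $A_t=c_\alpha g_\alpha\,\alpha!/r!$, where $\alpha=\alpha(t)$. The polarization inequality \cite[Chapter 1]{Din} gives $\|A\|_{\inj}\le(r^r/r!)\|f\|$. By \eqref{trivial},
\[
\max_{|\beta|=r-1}\Big(\sum_{i=1}^nc_{\beta+e_i}^2g_{\beta+e_i}^2\Big)^{1/2}\le r!\,\|A\|_{\fib}\le r^r\|f\| .
\]
The left-hand side dominates $\max_\alpha|c_\alpha g_\alpha|$. By Jensen's inequality, its expectation is also at least $\sqrt{2/\pi}$ times the first term in the statement.
\end{proof}

\begin{remark}\rm
Suppose that $c$ is the indicator of a nonempty family of $r$-subsets of $[n]$ in which each $(r-1)$-subset lies in at most one member. These are the partial Steiner systems of \cite{GMS}. The first term in Proposition~\ref{polynomials} then equals $1$. Comparing signs with Gaussian variables, we see that the expected norm of the polynomial with random signs is $\ll_r\sqrt{\log n}$, in place of the $\log^{3/2}n$ of \cite{GMS}. For random signs with arbitrary weights our results give only upper bounds. In that setting \eqref{problem} already fails for matrices \cite{Seg}.
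\end{remark}

\end{document}
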